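\documentclass[american]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\CP}{{\mathbb{C}\mathrm{P}}}
\newcommand{\ball}{{\mathbb{B}}}
\newcommand{\A}{{\mathcal{A}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\norm}[1]{{\lVert #1\rVert}}
\newcommand{\abs}[1]{{\lvert #1\rvert}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\ind}{ind}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{WSconjecture}{Weinstein conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

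\begin{document}

\title[The Weinstein conjecture for affine varieties]{The Weinstein conjecture for boundaries of smooth affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth complex affine variety meets a large sphere in a contact manifold. We prove that every contact form for this contact structure has a closed Reeb orbit. Nothing is assumed about the dimension, the first Chern class, rational curves, or the divisor at infinity. More generally, almost every large level of a proper function on the variety carries a periodic orbit. The proof counts Floer cylinders with a pole, and controls their degenerations with a finite dimensional model for the space of meromorphic disks.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A contact form $\alpha$ determines its Reeb field $R_\alpha$ through the conditions $\alpha(R_\alpha)=1$ and $\iota_{R_\alpha}d\alpha=0$.

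\begin{WSconjecture}
On a closed manifold, the Reeb field of every contact form has a closed orbit.
\end{WSconjecture}

In dimension $3$ this is a theorem of Taubes \cite{Taubes}. In higher dimensions it is open, and we do not settle it in general. Hofer's holomorphic disks \cite{Hofer} have been made to work there for the plastikstufe \cite{AH}, for Legendrian open books \cite{NR}, and for many connected sums \cite{GZ}. These arguments produce contractible orbits. As Niederkrüger and Rechtman point out, they must therefore fail on a manifold as simple as the unit cotangent bundle of a torus.

We prove the conjecture for a class that contains this example, and whose definition asks for no holomorphic curves, no symmetry and no knowledge of Floer homology. It consists of the links at infinity of \emph{all} smooth affine varieties (Theorem~\ref{thm:weinstein}). Among these contact manifolds are the boundaries of
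\begin{itemize}
\item[(a)] every smooth fiber of every polynomial map $\C^m\to\C^p$,
\item[(b)] the complement of every ample divisor, however singular, in every projective manifold.
\end{itemize}

Write the variety as $U=X\setminus D$, with $X$ projective and $D$ a normal crossings divisor. Several cases were known. If $X$ is uniruled, the result follows from work of Liu and Tian \cite{LT} and Lu \cite{Lu}. If $D$ is smooth, the boundary has a periodic Reeb flow and the theorem of Albers, Fuchs and Merry \cite{AFM} applies. Ganatra and Pomerleano \cite{GP} built a spectral sequence from the strata of $D$ to the symplectic cohomology of $U$, and showed that it degenerates if certain rational curves are absent or have vanishing counts. Pomerleano \cite{Pom} treated log Calabi--Yau varieties. In these cases Viterbo's criterion \cite{Viterbo} gives closed orbits. For a general variety the differentials are unknown, and might cancel all the orbits of the model Reeb flow. The local counterpart, the link of an isolated singularity, was studied by McLean \cite{McLean}.

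Let us describe the proof, which computes no Floer homology. For each component $D_i$ of $D$ we count Floer cylinders in $U$ with a single pole on $D_i$. This is a version of the logarithmic PSS map of \cite{GP,Pom}. Spheres can bubble off into $D$ at the pole. The main new point is that this happens in codimension two for every pair $(X,D)$: seen from $U$, bubbling is a drop in the order of a pole, and this is a complex analytic condition. We make this precise with an analytic form of the formal arc theorem of Grinberg, Kazhdan and Drinfeld \cite{GK,Drinfeld}.

The resulting chain map has two further properties. For Hamiltonians supported close to $D_i$ it is almost invertible, as a local form of the Seidel isomorphism \cite{SeidelPi}. If some Reeb flow has no closed orbits, it is homotopic to a map that hardly raises the action. Together these bound the spectral invariants of all Hamiltonians supported close to $D_i$. An almost commuting partition of unity, used as by Entov and Polterovich \cite{EP}, then leads to a contradiction. No virtual techniques are needed.

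\section{The main criterion}

Let $U\subset\C^m$ be a smooth closed algebraic subvariety of dimension $n\ge1$. We write $d^cf=-\frac1{4\pi}\,df\circ J$, so that $d^c\log\abs z^2=d\theta/2\pi$ on $\C^*$, and we give $U$ the Liouville form $d^c\abs z^2$. The Liouville field is complete, and $\abs z^2$ has finitely many critical values on $U$. Hence $U$ is the completion of the Liouville domain $U\cap\{\abs z\le R\}$ for large $R$.

\begin{definition}
The contact manifold $U\cap\{\abs z=R\}$ is the \textbf{link at infinity} of $U$. The \textbf{skeleton} of $U$ is the compact set of points with bounded Liouville trajectory.
\end{definition}

\begin{definition}
Let $A$ and $B$ be compact sets. A \textbf{step function of height $S$} for $(A,B)$ is a smooth function $F$ with values in $[0,S]$ that vanishes on $A$ and equals $S$ outside $B$. A function is \textbf{slow} if its Hamiltonian flow has no non-constant periodic orbit of period at most $1$, contractible or not.
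\end{definition}

\begin{theorem}\label{thm:main}
Let $U$ be a smooth affine variety, let $A$ be a compact neighborhood of its skeleton, and let $B\subset U$ be compact. Then the heights of the slow step functions for $(A,B)$ are bounded.
\end{theorem}

\begin{remark}
In other words, a relative Hofer--Zehnder capacity in the sense of Ginzburg and Gürel \cite{GG} is finite.
\end{remark}

\begin{theorem}\label{thm:weinstein}
Let $U$ be a smooth affine variety.
\begin{itemize}
\item[(i)] Every contact form for the contact structure on the link at infinity of $U$ has a closed Reeb orbit.
\item[(ii)] If $h\colon U\to[0,\infty)$ is smooth and proper, then almost every level of $h$ above its maximum on the skeleton carries a non-constant periodic orbit.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:weinstein}, assuming Theorem~\ref{thm:main}]
\textbf{(i)} Let $\alpha$ be a contact form on the link $M$. After changing its sign if necessary, the complement of the skeleton is $\bigl((0,\infty)\times M,\,r\alpha\bigr)$. If $\alpha$ has no closed Reeb orbit, then every function of $r$ is slow. This contradicts Theorem~\ref{thm:main}.

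\textbf{(ii)} We repeat the argument of Hofer, Zehnder and Struwe, compare \cite{GG}. Let $A=\{h\le v_0\}$, with $v_0$ above the maximum on the skeleton. For $v>v_0$ let $S(v)$ be the supremum of the heights of slow step functions for $(A,B)$, over all compact $B\subset\{h<v\}$. It is finite and monotone. So almost every $v$ is a regular value of $h$ at which $S$ is differentiable.

For such a $v$ take $C>S'(v)$ and $v'>v$ close to $v$. Let $f$ rise from $0$ to $C(v'-v)$ inside $(v,v')$, with $0\le f'\le2C$. Then $f\circ h$ is not slow, for otherwise adding it to slow step functions would give $S(v')\ge S(v)+C(v'-v)$. Thus $h$ has orbits of period at most $2C$ on levels tending to $v$. A subsequence converges to an orbit on $\{h=v\}$.
\end{proof}

The rest of this section reduces Theorem~\ref{thm:main} to a statement about one component of the divisor at infinity.

\subsection*{Kähler forms adapted to the divisor}
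By Hironaka's theorem, $U=X\setminus D$ with $X$ smooth and projective and $D=D_1\cup\dots\cup D_k$ a simple normal crossings divisor. We may assume that $U\subset\C^m$ extends to a morphism $X\to\CP^m$, and that $L=\sum w_jD_j$ is very ample for some integers $w_j\ge1$. Put $w=\sum w_j$.

Let $\sigma_j$ be the section of $L_j=\mathcal O(D_j)$ defining $D_j$. Choose Hermitian metrics with $\norm{\sigma_j}\le1$, with Chern connections $\nabla$, and put
\[
\ell_j=-\log\norm{\sigma_j}^2,\qquad \alpha_j=d^c\ell_j,\qquad \Omega_j=d\alpha_j\;.
\]
The forms $\Omega_j$ are smooth on $X$, and $\alpha_j$ has period $-1$ around $D_j$. We choose the metrics so that $\omega_X=\sum w_j\Omega_j$ is a Kähler form.

Fix $0<\epsilon<1/6$ so small that $\sum(w_j-\mu_j)\Omega_j$ lies between $\omega_X/2$ and $2\omega_X$ whenever all $\mu_j\in[0,\epsilon]$. Lemma~\ref{lem:small} will impose one more upper bound on $\epsilon$, which depends only on the choices made so far. For small $\tau>0$ define
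\[
\phi=\sum_j\Bigl(w_j\ell_j+\epsilon\log\bigl(\norm{\sigma_j}^2+\tau^2\bigr)\Bigr),\qquad
\mu_j=\frac{\epsilon\,\norm{\sigma_j}^2}{\norm{\sigma_j}^2+\tau^2},\qquad
b_j=\frac{\tau\,\norm{\sigma_j}}{\norm{\sigma_j}^2+\tau^2}\;.
\]
Then $d\mu_j=-\epsilon b_j^2\,d\ell_j$, and
\begin{equation}\label{eq:forms}
\lambda:=d^c\phi=\sum_j(w_j-\mu_j)\,\alpha_j,\qquad
\omega:=d\lambda=\sum_j(w_j-\mu_j)\,\Omega_j+\epsilon\sum_jb_j^2\,d\ell_j\wedge\alpha_j\;.
\end{equation}
The form $\omega$ is a Kähler form on $X$ in the class of $L$. Norms are taken in its metric unless stated otherwise, and $O(\cdot)$ is always uniform in $\tau$. By \eqref{eq:forms}, the forms $b_j\,d\ell_j$ and $b_j\alpha_j$ are $O(1)$, and so is $\norm{\sigma_j}\,\alpha_j$. We write $Z$ for the Liouville field of $\lambda$, and $Z^s$ for its flow. Hamiltonian fields are defined by $\iota_{X_H}\omega=-dH$.

\begin{lemma}\label{lem:estimates}
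\begin{itemize}
\item[(i)] On $\{\norm{\sigma_i}\le2\tau\}$ we have $\{\mu_i,\mu_j\}=O(\tau)$ for all $j$.
\item[(ii)] Where $\mu_i\le\epsilon/2$ and all $\mu_j\ge\epsilon/4$, we have $d\mu_i(Z)=-(w_i-\mu_i)+O(\tau^{1/2})$.
\item[(iii)] There are a compact set $U_0\subset U$ and a number $T$, both independent of $\tau$, such that $\phi$ has no critical point outside $U_0$ and no trajectory of $Z$ spends more than time $T$ in $U\setminus U_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Near $D_i$ there is a smooth complex linear bundle map $\nu\colon L_i\to TX$ such that
\begin{equation}\label{eq:nu}
\nabla_{\nu(e)}\sigma_i=e,\qquad \nabla_{\nu(e)}\sigma_j/\sigma_j\ \text{ is smooth for } j\ne i\;.
\end{equation}
Indeed, in coordinates adapted to $D$ a multiple of $\partial/\partial z_i$ will do, and local choices can be patched. Put $Y_i=\nu(2\pi\sqrt{-1}\,\sigma_i)$. Then $d\ell_i(Y_i)=0$ and $\alpha_i(Y_i)=-1$. The $\omega_X$--length of $Y_i$ is $O(\norm{\sigma_i})$, and so are $d\ell_j(Y_i)$ and $\alpha_j(Y_i)$ for $j\ne i$. Inserting this into \eqref{eq:forms} gives
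\[
X_{\mu_i}=Y_i+O(\norm{\sigma_i}),\qquad
\lambda(Y_i)=-(w_i-\mu_i)+O(\norm{\sigma_i}),\qquad
\abs{Y_i}^2=O(\norm{\sigma_i}^2+b_i^2)\;.
\]
The first formula proves (i).

If $\mu_j\ge\epsilon/4$, then $b_j\norm{\sigma_j}\ge\tau/4$, and so $\alpha_j=O(\tau^{-1/2})$. In the region of (ii) we therefore have $\lambda=O(\tau^{-1/2})$. Since $d\mu_i(Z)=\lambda(X_{\mu_i})$, (ii) follows.

For (iii), choose $r_0$ such that $\lambda(Y_i)\le-1/2$ on $\{\norm{\sigma_i}\le r_0\}$, and let $U_0$ be the set where all $\norm{\sigma_i}\ge r_0$. Put $\ell_*=-\log\tau^2$, $d_j=\min(\ell_j,\abs{\ell_j-\ell_*})$ and $d=\max_jd_j$. Then $\abs{Y_i}^2=O(e^{-d_i})$, while $d_j$ is bounded where $\norm{\sigma_j}\ge r_0$. So outside $U_0$ we have $d\phi(Z)=4\pi\abs\lambda^2\ge C^{-1}e^{d}$.

The $j$--th summand of $\phi$ is a $w_j$--Lipschitz function of $\ell_j$. Hence $\phi$ is within distance $wd$ of the set $\Pi$ of the at most $2^k$ values obtained by setting each $\ell_j$ equal to $0$ or $\ell_*$. The time spent outside $U_0$ is thus at most
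\[
C\int_\R e^{-\operatorname{dist}(y,\Pi)/w}\,dy\le2^{k+1}wC\;.\qedhere
\]
\end{proof}

Fix a number above the values of $\phi$ on $U_0$ for all small $\tau\ge0$, and let $W_\tau$ be the corresponding sublevel set of $\phi$. The $(W_\tau,\lambda)$ form a smooth family of Liouville domains that includes $\tau=0$. Their completions are therefore related by a smooth family of symplectomorphisms $\psi_\tau\colon\widehat W_0\to\widehat W_\tau$ \cite[Proposition~11.8]{CE}. Let $r$ be the radial coordinate of $\widehat W_\tau$, so that $W_\tau=\{r\le1\}$ and $dr(Z)=r$. By Lemma~\ref{lem:estimates}.(iii), we may regard $(U,\lambda)$ as a subset of $\{r\le e^T\}\subset\widehat W_\tau$.

The manifold $\widehat W_0$ is symplectomorphic to $(U,dd^c\abs z^2)$, compare \cite{SeidelBiased}. Indeed, both $\phi|_{\tau=0}$ and $\log(1+\abs z^2)$ are strictly plurisubharmonic on $U$, and each is the sum of a positive combination of the $\ell_j$ and a smooth function on $X$. Their convex combinations have no critical points near $D$, as one sees by differentiating along $JY_i$. So their large sublevel sets are Liouville homotopic.

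\subsection*{Spectral invariants}
The action of a loop $\gamma$ is $\A(\gamma)=\int_0^1H_t(\gamma)\,dt-\int_\gamma\lambda$. For a compactly supported Hamiltonian $H$ on $\widehat W_\tau$ and $a>0$, let $\HF^{>a}(H)$ be the Floer homology of the quotient complex generated by the $1$--periodic orbits of action greater than $a$. All complexes are ungraded, have coefficients in $\Z_2$, and include all homotopy classes of orbits.

We use the spectral invariant $c(H)$ of Frauenfelder and Schlenk \cite{FS}. It is the level above which the image of the fundamental class in $\HF^{>a}(H)$ vanishes, and it has the following properties.
\begin{itemize}
\item[(S1)] $c(H)$ is the action of a $1$--periodic orbit, and $c(H)-c(K)\le\int_0^1\max(H_t-K_t)\,dt$.
\item[(S2)] $c(H\#K)\le c(H)+c(K)$, where $H\#K$ generates the composition of the flows.
\item[(S3)] $c(H)=\max H$ if $H$ is autonomous and $C^2$--small.
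\item[(S4)] If $0<a<a'<c(H)$, then the map $\HF^{>a}(H)\to\HF^{>a'}(H)$ is not zero.
\end{itemize}
The action spectrum is nowhere dense. So (S1) shows that $c$ is invariant under reparameterizations of time, and that $c(e^sH\circ Z^{-s})=e^sc(H)$. Applying (S1) and (S3) to the family $sH$ shows that $c(H)=\max H$ if $H$ is slow. Finally, (S1) and (S2) give for autonomous Hamiltonians
\begin{equation}\label{eq:sum}
c(H+K)\le c(H)+c(K)+\max\abs{\{H,K\}}\;.
\end{equation}

The next statement is proved in Sections~\ref{sec:pole} and~\ref{sec:invert}.

\begin{proposition}\label{prop:key}
The following holds for all sufficiently small $\tau$. Let $N\ge e^T$, and suppose that $\widehat W_\tau$ carries a slow step function of height $S\ge Nw$ for $\bigl(\{r\le e^T\},\{r\le N\}\bigr)$. Then $c(H)\le6Nw$ for every $i$ and every Hamiltonian $H$ with compact support in $U\cap\{\norm{\sigma_i}<2\tau\}$.
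\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:key}]
The substitution $F\mapsto e^sF\circ Z^{-s}$ preserves slowness, and the Liouville flow pushes a neighborhood of the skeleton over any compact set. It is therefore enough to treat one compact set $A$ of our choice, together with all $B$. In this form the statement is invariant under symplectomorphisms, and we prove it in $\widehat W_0$.

Choose $A$ with $\psi_\tau(A)\supset\{r\le e^T\}$ for all small $\tau$. Given $B$, choose $N\ge e^T$ with $\psi_\tau(B)\subset\{r\le N\}$ for all small $\tau$. Let $F$ be a slow step function of height $S\ge Nw$, and move it to $\widehat W_\tau$ by $\psi_\tau$.

Take cut-off functions $\chi_0,\chi_1\colon[0,\epsilon]\to[0,1]$. The first vanishes near $0$ and equals $1$ on $[\epsilon/4,\epsilon]$. The second equals $1$ on $[0,\epsilon/2]$ and vanishes on $[3\epsilon/4,\epsilon]$. Put
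\[
G_i=\chi_1(\mu_i)\prod_j\chi_0(\mu_j),\qquad G=\sum_iG_i\;.
\]
The condition $\mu_j\le3\epsilon/4$ implies $\norm{\sigma_j}<2\tau$. So Proposition~\ref{prop:key} applies to all multiples of $G_i$, and Lemma~\ref{lem:estimates}.(i) gives $\{G_i,G_j\}=O(\tau)$. By \eqref{eq:sum},
\begin{equation}\label{eq:shell}
c(yG)\le6kNw+O(y^2\tau)\qquad\text{for all } y>0\;.
\end{equation}

We have $G\ge1$ on the shell $\{\epsilon/4\le\min_j\mu_j\le\epsilon/2\}$. By Lemma~\ref{lem:estimates}.(ii), the function $\min_j\mu_j$ decreases there along $Z$, at a rate between $1/2$ and $2w$. Every trajectory leaving $W_\tau$ thus crosses the shell exactly once, during a time interval in $[0,T]$ of length at least $\epsilon/(8w)$. The end points of this interval depend continuously on the trajectory.

Put $\delta=\epsilon/(20w)$. Subtracting from $\log r$ a smooth approximation of the midpoint of the interval, we obtain a smooth function $\rho$ on the complement of the skeleton with the following properties: $d\rho(Z)=1$, the set $\{\abs\rho\le\delta\}$ lies in the shell, and $\log r-T\le\rho\le\log r$. Let $\chi\ge0$ have support in $(-\delta,\delta)$ and satisfy $\sum_{p\in\Z}\chi(\,\cdot-p\delta)=1$. Then $\chi(\rho)\le G$.

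Now choose $f\ge0$ with support in $(0,S)$, with maximum $S/3$ and with $\abs{f'}\le1$. The function $f\circ F$ is slow and is supported in $\{1\le r\le N\}$. Hence $c(f\circ F)=S/3$, and
\[
f\circ F\le\frac S3\sum_p\chi(\rho-p\delta)\;,
\]
where $p$ runs over the integers with $-T-\delta\le p\delta\le\log N+\delta$. The summands Poisson commute, and $\chi(\rho-p\delta)=\chi(\rho)\circ Z^{-p\delta}$. From \eqref{eq:sum} and \eqref{eq:shell} we get
\[
\frac S3\le\sum_pe^{p\delta}\,c\Bigl(\frac S3\,e^{-p\delta}G\Bigr)\le6kNw\sum_pe^{p\delta}+O(S^2\tau)\;.
\]
None of $S$, $N$, $T$, $\delta$ depends on $\tau$. Letting $\tau\to0$ bounds $S$ in terms of $N$.
\end{proof}

\section{Floer cylinders with a pole}\label{sec:pole}

Fix $\tau$, $N$, $i$, $H$ and the slow step function $F$ of Proposition~\ref{prop:key}, and put $a=4Nw$. Let $V$ be a relatively compact open subset of $U\cap\{\norm{\sigma_i}<2\tau\}$ that contains the support of $H$. By reparameterizing time and perturbing, we may assume that $H_t=0$ for $t$ near $0$, and that the orbits of action at least $1$ are non-degenerate. They lie in $V$, and there are finitely many.

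Let $J_t$ be a generic family of compatible almost complex structures, close to the integrable structure $J$, and equal to $J$ outside $V$ and for $t$ near $0$. As $\phi$ is plurisubharmonic, Floer trajectories in $U$ obey a maximum principle. They define complexes $C^{>v}$ that compute $\HF^{>v}(H)$ for $v\ge1$. We use Gromov compactness, and transversality and gluing for Floer's equation, in their standard forms, see \cite{MS}.

\subsection*{The equation}
We first make room for $F$ inside $X$. Choose $\kappa$ with $\overline V\cup W_\tau\subset\{\phi<\kappa\}$. Let $g$ be convex, with $g'=1$ below $\kappa$ and $g'=N$ above $\kappa+1$, and put $\hat\lambda=d^cg(\phi)=g'(\phi)\lambda$. Then $\hat\omega=d\hat\lambda$ is a Kähler form on $X$, equal to $\omega$ on $V$ and to $N\omega$ near $D$.

The map $x\mapsto Z^{\log g'(\phi(x))}(x)$ embeds $U$ in $\widehat W_\tau$ and pulls $\lambda$ back to $\hat\lambda$. Let $K$ be the pull-back of $-F$. It is a slow function on $(X,\hat\omega)$ with
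\[
K\le0,\qquad K=0\ \text{ on } \{\phi\le\kappa\},\qquad K=-S\ \text{ on } \{\phi\ge\kappa+1\}\;.
\]
In particular $H$ and $H+K$ have the same orbits of positive action.

Let $\Sigma=\R\times\R/\Z$ with coordinates $(s,t)$, and let $z_0=(0,0)$. Let $\beta$ be a $1$--form on $\Sigma$ that vanishes near $z_0$. We require that either $\beta=0$, or
\[
d\beta\ge0,\qquad \beta=0\ \text{ for } s\ll0,\qquad \beta=dt\ \text{ for } s\gg0\;.
\]

\begin{definition}
A \textbf{cylinder with a pole} is a solution $u\colon\Sigma\to X$ of
\begin{equation}\label{eq:floer}
\bigl(du-X_H\otimes dt-X_K\otimes\beta-X_{\mathfrak h}\bigr)^{0,1}=0
\end{equation}
that converges to orbits $x_\pm$ as $s\to\pm\infty$, meets $D_i$ transversely at $z_0$, and has no other intersection with any $D_j$. We always assume $\A(x_+)>a$.
\end{definition}

Here $\mathfrak h$ is a generic small perturbation. It is a $1$--form on $\Sigma$ with values in functions supported in $V$, which vanishes near $z_0$ and decays exponentially. Every solution enters $V$, so such perturbations achieve transversality.

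The form $\hat\lambda$ has period $-Nw_i$ around the pole, and $K\,d\beta\le0$. So the energy satisfies
\begin{equation}\label{eq:energy}
0\le E(u)\le\A(x_-)-\A(x_+)+Nw_i+\eta\;,
\end{equation}
where the error $\eta$ caused by $\mathfrak h$ is as small as we like. If $\beta=0$, we can measure energy with $\omega$ instead, and replace $Nw_i$ by $w_i$. There are finitely many orbits, so $\eta$ may be dropped from inequalities between their actions.

\begin{lemma}\label{lem:C0}
\begin{itemize}
\item[(i)] If a cylinder with a pole maps an embedded circle $\gamma\subset\Sigma\setminus\{z_0\}$ into $\{\phi\ge\kappa+2\}$, then $\bigl|\int_\gamma u^*\hat\lambda\bigr|\le Nw_i$.
\item[(ii)] Outside any neighborhood of $z_0$, cylinders with a pole have uniformly bounded derivatives and stay in a compact subset of $U$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\chi$ increase from $0$ to $1$ on $[\kappa+1,\kappa+2]$. The map $u$ is holomorphic where $\phi\ge\kappa+1$, so $u^*d(\chi(\phi)\hat\lambda)\ge0$. Apply Stokes' theorem on each of the two components of $\Sigma\setminus\gamma$.

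(ii) Take a sequence of such cylinders, translated by arbitrary amounts in $s$. By \eqref{eq:energy}, a subsequence converges in $X$, up to bubbling at finitely many points, to a solution $u_\infty$.

Suppose that $u_\infty$ lies in $D$. Then the cylinders map some circle $\gamma=\{s\}\times\R/\Z$ close to $D$. By (i), its action $\int_\gamma(H\,dt+K\beta-\hat\lambda)$ is at most $Nw_i$. But the energy inequality on $[s,\infty)\times\R/\Z$ shows that this action is at least $\A(x_+)-Nw_i-\eta>2Nw$.

So $u_\infty$ meets $D$ in isolated points, with positive multiplicities. Near any point of $\Sigma$, the intersection number of the sequence with $L$ is that of $u_\infty$ plus the degrees of the bubbles, and every bubble has positive degree. Away from the pole this number is zero. Hence there are neither bubbles nor intersections there.
\end{proof}

\subsection*{Meromorphic disks}
It remains to understand the pole. Let $\Delta$ be a closed disk around $z_0$ near which \eqref{eq:floer} is the Cauchy--Riemann equation for $J$, and identify it with the unit disk. In this subsection we embed $U$ in $\C^m$ by the sections of $L$, divided by the one that defines $\sum w_jD_j$. A cylinder with a pole then restricts to a meromorphic map $\Delta\to\C^m$ with a pole of order $w_i$.

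Let $\B$ be the algebra of holomorphic functions of class $W^{2,2}$ on $\Delta$, and put
\[
\M=\bigl\{f\in\B^m\bigm| z^{-w_i}f(z)\in U\text{ for } z\ne0\bigr\},\qquad
\M'=\bigl\{f\in\M\bigm| f(0)=0\bigr\}\;.
\]
Thus $\M'$ is the locus where the order of the pole drops. The proof of the next lemma adapts Drinfeld's argument \cite{Drinfeld}.

\begin{lemma}\label{lem:model}
Let $f_0\in\M$ be holomorphic on a neighborhood of $\Delta$. There are linear coordinates $(x,y)\in\C^n\times\C^{m-n}$, analytic subsets $Y'\subset Y$ of a finite dimensional complex manifold $O$, a ball $\ball\subset\B^n$, and a holomorphic map $\Phi\colon O\times\ball\to\B^m$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi$ maps $Y\times\ball$ homeomorphically onto a neighborhood of $f_0$ in $\M$. The inverse is the restriction of a holomorphic map, and $Y'\times\ball$ corresponds to $\M'$.
\item[(ii)] The functions $x$ are local coordinates on $U$ along the boundary loops of these disks. The $x$--component of $\Phi(o,\xi)$ has the form $x_o+q_o^2\,\xi$, where $q_o$ is a polynomial without zeros on $\partial\Delta$.
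\end{itemize}
\end{lemma}

\begin{proof}
Choose generic linear coordinates, and $m-n$ generic linear combinations of generators of the ideal of $U$. At a given point of $U$, their $y$--derivative is invertible unless the choice lies in a proper algebraic subset. So generically it is invertible along the whole boundary loop of $z^{-w_i}f_0$. Near this loop the $m-n$ equations define $U$.

After clearing denominators they become a polynomial equation $P(z,x,y)=0$ for $f=(x,y)$. By the identity theorem, it defines $\M$ near $f_0=(x_0,y_0)$. Put
\[
C=\partial_yP,\qquad Q=z\det C,\qquad C^\sharp=z\operatorname{adj}C\;,
\]
so that $C^\sharp C=Q\cdot\mathrm{Id}$. For $f$ near $f_0$, the function $Q(x,y)\in\B$ is a unit times a monic polynomial $q$ whose roots lie in the open disk. This polynomial has fixed degree $d$, vanishes at $0$, and depends holomorphically on $f$. Weierstrass division gives, again holomorphically,
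\begin{equation}\label{eq:division}
x=x_0+\bar x+q^2\xi,\qquad y=y_0+\bar y+q\zeta\;,
\end{equation}
where $\bar x$ and $\bar y$ are polynomials of degree less than $2d$ and $d$. Let $O$ be a small neighborhood of the base point in the space of triples $o=(q,\bar x,\bar y)$, and write $y_1=y_0+\bar y$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
C^\sharp(x,y_1)\,P(x,y)=(C^\sharp P)(x,y_1)+q\,Q(x,y_1)\,\zeta+q^2R\;,
\end{equation}
where $R$ is a polynomial expression that vanishes to second order in $\zeta$. Define $Y\subset O$ by the conditions
\[
q\ \text{ divides }\ Q(x,y_1),\qquad q^2\ \text{ divides }\ (C^\sharp P)(x,y_1)\;.
\]
These are finitely many holomorphic equations, and they do not involve $\xi$. If $f\in\M$, then $o\in Y$: the first condition holds because $Q(x,y_1)\equiv Q(x,y)$ modulo $q$, and the second follows from \eqref{eq:taylor}.

Conversely, for $(o,\xi)$ near the base point let $P_1$ and $Q_1$ be the quotients in the divisions of $(C^\sharp P)(x,y_1)$ by $q^2$ and of $Q(x,y_1)$ by $q$. At the base point $P_1=0$ and $Q_1$ is a unit. By the implicit function theorem, the equation
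\[
P_1+Q_1\zeta+R=0
\]
has a unique small solution $\zeta$, which is holomorphic in $(o,\xi)$. We define $\Phi(o,\xi)$ by \eqref{eq:division}.

For $o\in Y$, this equation is equivalent to $P(x,y)=0$, by \eqref{eq:taylor} and because $C^\sharp$ is invertible on $\partial\Delta$. Moreover $q$ divides $Q(x,y)$, which has $d$ zeros, so $q$ is the polynomial associated with $\Phi(o,\xi)$. The two constructions are therefore inverse to each other. Finally $q(0)=0$, so $f(0)$ depends only on $o$. Its vanishing defines $Y'$.
\end{proof}

\begin{proposition}\label{prop:compact}
Consider a generic family of equations \eqref{eq:floer} with $p\le1$ parameters. Let $u_l$ be cylinders with a pole, with fixed limits and fixed index, such that $\ind u_l+p\le1$. Then a subsequence converges without bubbling to a broken cylinder, which consists of Floer trajectories in $U$ and one cylinder with a pole.
\end{proposition}

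\begin{proof}
By Lemma~\ref{lem:C0}, a subsequence converges outside $z_0$ to a broken solution in $U$. The orbits at which it breaks have action greater than $1$, so they are non-degenerate. Let $u$ be the piece that contains $z_0$. By Cauchy's formula, the maps $f_l=z^{w_i}u_l|_\Delta$ converge in $\M$ to $f=z^{w_i}u|_\Delta$. If $f\notin\M'$, then the $u_l$ converge smoothly on $\Delta$ as maps to $X$, and we are done. We show that $f\in\M'$ does not occur.

Fix in advance countably many charts as in Lemma~\ref{lem:model} that cover all possible $f$. In each chart let $Y_d$ be the union of the $d$--dimensional irreducible components of $Y$ that are not contained in $Y'$. Then $Y_d\cap Y'$ is a countable union of complex manifolds $Y''$ of dimension less than $d$.

For each $Y''$ consider the following boundary value problem. The unknowns are $(o,\xi)\in Y''\times\ball$ and a solution of \eqref{eq:floer} on $\Sigma\setminus\operatorname{int}\Delta$ with values in $U$, which has to agree with $z^{-w_i}\Phi(o,\xi)$ on $\partial\Delta$.

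If we keep $o$ fixed, the linearized boundary condition says that the $x$--components of a variation lie in $z^{-w_i}q_o^2\,\B^n$. Glue the trivial bundle over $\Delta$ to the pull-back of $TU$ over the exterior, using $dx$ and the transition function $z^{-w_i}q_o^2$. As $\bar\partial$ is surjective on $\Delta$, the linearized problem has the same kernel and cokernel as the resulting Cauchy--Riemann operator on $\Sigma$. It is therefore Fredholm, and its index $\ind_0$ is locally constant and additive under breaking. Letting $o$ vary, we obtain a Fredholm problem of index $\ind_0+2\dim_\C Y''$.

Elements of the cokernel satisfy unique continuation on the exterior, and every solution enters $V$. So varying $\mathfrak h$ makes the linearization surjective. By the Sard--Smale theorem, all these countably many problems are regular for a generic family.

The holomorphic disks in $X$ that meet $D$ as a cylinder with a pole does form a complex Hilbert manifold, which is an open subset of $\M\setminus\M'$. By Lemma~\ref{lem:model}.(i) it is biholomorphic near $f_l$ to an open subset of $Y\times\ball$. So $Y$ is smooth at the corresponding point $o_l$, say of dimension $d$ for all $l$, and
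\[
\ind u_l=\ind_0u_l+2d\;.
\]
If $f\in\M'$, then $o_l$ converges to a point of $Y_d\cap Y'$, and $u$ solves the problem for one of the $Y''$. The Floer trajectories in the limit have non-negative index, so $\ind_0u\le\ind_0u_l$. Thus $u$ lies in a manifold of dimension at most
\[
\ind_0u_l+2(d-1)+p=\ind u_l+p-2<0\;,
\]
which is absurd.
\end{proof}

The same proof applies if the parameter is a gluing length that tends to infinity. So counting cylinders with a pole defines chain maps and chain homotopies in the usual way. For $\beta=0$ we obtain a chain map
\[
\Theta\colon C^{>a}\to C^{>a+w_i}
\]
that raises the action by at most $w_i$. The slow function enters through the next statement.

\begin{proposition}\label{prop:slow}
There is a chain map $\Theta'\colon C^{>a}\to C^{>a+w_i}$ that raises the action by at most $1/2$, such that
\[
\Theta+\Theta'=\partial\Lambda+\Lambda\partial\qquad\text{as maps } C^{>a}\to C^{>a+Nw_i}\;,
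\]
where $\Lambda$ raises the action by at most $Nw_i$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the monotone continuation map from $H$ to $H+K$. The two complexes have the same generators, and $\Gamma(x)$ is the sum of $x$ and of orbits of lower action. So $\Gamma$ is an isomorphism, and neither $\Gamma$ nor its inverse raises the action.

Use cylindrical coordinates $(s',t')$ on a small punctured disk around $z_0$ on which $H_t=0$, $J_t=J$ and $\mathfrak h=0$. The puncture is at $s'=-\infty$. Choose $\beta$ equal to $dt'$ on a very long annulus in this disk, with $d\beta$ supported between the annulus and $z_0$. Let $\Theta_1$ be the resulting chain map from the complex of $H$ to that of $H+K$.

Gluing the equations for $\Theta$ and $\Gamma$ also gives an equation of the form \eqref{eq:floer}, and the admissible forms $\beta\ne0$ form a convex set. So $\Gamma\Theta$ and $\Theta_1$ are chain homotopic. By \eqref{eq:energy}, the homotopy raises the action by at most $Nw_i$, however long the annulus is. We put $\Theta'=\Gamma^{-1}\Theta_1$, and it remains to estimate $\Theta_1$.

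Let $u$ be counted by $\Theta_1$, and let $\gamma=u(s',\cdot)$ be a loop in the annulus. The energy identity on the part of $\Sigma$ outside this loop gives
\[
\A(x_+)\le\A(x_-)+\A_K(\gamma)+\eta,\qquad\text{where }\ \A_K(\gamma)=\int_0^1K(\gamma)\,dt'-\int_\gamma\hat\lambda\;.
\]
We claim that, if the annulus is long enough, every such $u$ has a loop with $\A_K(\gamma)\le1/4$. The energy is bounded independently of the length. So along any sequence of solutions with lengths tending to infinity, there are loops with $\norm{\dot\gamma-X_K}_{L^2}\to0$. A subsequence of them converges in $W^{1,2}$ to a $1$--periodic orbit of $K$ in $X$. As $K$ is slow, this orbit is a point.

If the point lies in $U$, then $\A_K(\gamma)$ tends to a value of $K$, which is at most $0$. If it lies in $D$, then Lemma~\ref{lem:C0}.(i) gives $\A_K(\gamma)\le-S+Nw_i\le0$. This proves the claim and the proposition.
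\end{proof}

\section{Inverting the pole}\label{sec:invert}

In this section $\beta=0$, and energy is measured with $\omega$. For $v\ge a+3\epsilon$ let $\HF_v$ be the homology of the complex generated by the orbits with action in the window $(v-3\epsilon,v]$. Let $\iota\colon\HF_v\to\HF_{v+\epsilon}$ be the natural map.

\begin{proposition}\label{prop:invert}
If $\tau$ is small, then for every $v\ge a+3\epsilon$ there is a map $\Psi\colon\HF_{v+w_i}\to\HF_{v+\epsilon}$ with $\Psi\Theta=\iota$ and $\Theta\Psi=\iota$.
\end{proposition}

The bound on $\tau$ will not depend on $H$ or $F$. To construct $\Psi$, we close up a neighborhood of $D_i$ to a $\CP^1$--bundle, and put the pole on the section at infinity.

\subsection*{The ruled model}
Let $\pi\colon P\to D_i$ be the projective completion of $L_i|_{D_i}$. We call the zero section $E_0$, the section at infinity $E_\infty$, and the $E_j=\pi^{-1}(D_j\cap D_i)$ for $j\ne i$ the \textbf{divisors} of $P$.

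Apply the formulas \eqref{eq:forms} to the tautological section in place of $\sigma_i$, and to $\pi^*\sigma_j$ for $j\ne i$. We mark the resulting objects with a superscript $P$. The form $\omega^P$ is a Kähler form on $P$ whose fibers have area $\epsilon$. The periods of $\lambda^P$ around $E_0$, $E_\infty$ and $E_j$ are $-w_i$, $w_i-\epsilon$ and $-w_j$.

\begin{lemma}\label{lem:ruled}
There are a smooth perturbation $\lambda'$ of $\lambda^P$ and an almost complex structure $J'$ on $P$ with the following properties.
\begin{itemize}
\item[(i)] $\omega':=d\lambda'=\omega^P+O(\tau)$ and $J'=J^P+O(\tau)$, in the metric of $\omega^P$.
\item[(ii)] The divisors are $J'$--complex, and $J'$ agrees with $J^P$ on their normal bundles.
\item[(iii)] A diffeomorphism from the disk bundle $\{\norm e\le10\tau\}\subset P$ to $\{\norm{\sigma_i}\le10\tau\}\subset X$ identifies $\norm e$, $\lambda'$, $J'$ and the divisors with $\norm{\sigma_i}$, $\lambda$, $J$ and the $D_j$.
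\end{itemize}
\end{lemma}

\begin{proof}
For a small vector $e\in L_i$ over $x\in D_i$, solve $\dot x=\nu(e)$ while transporting $e$ in parallel, with $\nu$ as in \eqref{eq:nu}. The position at time $1$ defines a tubular neighborhood $\Upsilon$ of $D_i$. Up to parallel transport, $\sigma_i\circ\Upsilon$ is the tautological section. For $j\ne i$, the section $\sigma_j\circ\Upsilon$ is $\pi^*\sigma_j$ times a smooth function that equals $1$ on $E_0$. So, for all $j$, the differences $\Upsilon^*\ell_j-\ell_j^P$ and $\Upsilon^*\alpha_j-\alpha_j^P$ are smooth, and their pull-backs to $E_0$ vanish.

On $\{\norm e\le20\tau\}$, a vertical unit vector has size $O(\tau)$ in any fixed metric. Hence every fixed smooth covariant tensor whose pull-back to $E_0$ vanishes is $O(\tau)$ there. This applies to the differences above, and gives
\[
\Upsilon^*b_j=(1+O(\tau))\,b_j^P,\qquad \Upsilon^*\mu_j-\mu_j^P=O(\tau)\,(b_j^P)^2\;.
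\]
By \eqref{eq:forms}, the pull-backs of $\lambda$, of $\omega$ and of the Kähler metric differ from their counterparts on $P$ by $O(\tau)$. The same then holds for $\Upsilon^*J$.

Let $\chi$ be a fixed function of $\norm e/\tau$ that equals $1$ below $10$ and $0$ above $20$. Then $d\chi=O(1)$. Put
\[
\lambda'=\lambda^P+\chi\,(\Upsilon^*\lambda-\lambda^P),\qquad I=J^P+\chi\,(\Upsilon^*J-J^P),\qquad J'=I\,(-I^2)^{-1/2}\;.
\]
Both $J^P$ and $\Upsilon^*J$ satisfy (ii), and hence so does $J'$.
\end{proof}

For small $\tau$ the form $\omega'$ tames $J'$. Scaling $\chi$ down to $0$ connects $(\omega',J')$ to $(\omega^P,J^P)$ through pairs that satisfy (i) and (ii).

We transfer $H$, $J_t$ and $\mathfrak h$ to $P$. We consider solutions of \eqref{eq:floer} in $P$ that avoid the $E_j$ and meet each of $E_0$ and $E_\infty$ at most once, transversely and at a prescribed point of $\Sigma$. Up to $\eta$, their energy is
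\begin{equation}\label{eq:energyP}
\A(x_-)-\A(x_+)+w_i\,(u\cdot E_0)-(w_i-\epsilon)\,(u\cdot E_\infty)\;.
\end{equation}
We call such a solution \textbf{small} if its energy is at most $4\epsilon$ and $\A(x_+)>a$. We use the same word for Floer trajectories in $U$ and for cylinders with a pole in $X$.

\begin{lemma}\label{lem:small}
The following holds if $\epsilon$, and then $\tau$, are small enough.
\begin{itemize}
\item[(i)] A non-constant holomorphic sphere in $P$ of area at most $4\epsilon$ has intersection number $0$ with the $E_j$. It has the same intersection number $m\ge1$ with $E_0$ and $E_\infty$, area $m\epsilon$, and Chern number $2m$.
\item[(ii)] Small solutions in $X$, and small solutions in $P$ that avoid $E_\infty$, stay in the region of Lemma~\ref{lem:ruled}.(iii).
\item[(iii)] If $u_l$ are small solutions in $P$, then no sequence of loops $u_l(s_l,\cdot)$ avoiding the divisors converges in $C^1$ to a constant loop outside $V$.
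\end{itemize}
\end{lemma}

\begin{proof}
We have $\omega\ge\omega_X/2$ and $\omega^P\ge\pi^*\omega_X/2$. So a fixed form on $X$, or the pull-back to $P$ of a fixed form on $D_i$, is bounded by a constant that depends neither on $\epsilon$ nor on $\tau$. In this proof $C$ denotes such constants.

(i) The integrals of $\pi^*\Omega_j$ (for all $j$) and of $\pi^*c_1(D_i)$ over the sphere are integers bounded by $C\epsilon$, so they vanish. The claims follow from $E_0-E_\infty=\pi^*c_1(L_i)$, from $c_1(P)=E_0+E_\infty+\pi^*c_1(D_i)$, and from the periods of $\lambda'$.

(ii) Put $\vartheta=\log(\norm{\sigma_i}^2/4\tau^2)$. The solution $u$ is holomorphic where $\vartheta\ge0$, its ends lie in $\{\vartheta<0\}$, and $\{\vartheta\le3\}$ lies in the common region. Let $\chi_1$ increase from $0$ to $1$ on $[0,3]$, with $\chi_1'\ge1/4$ on $[1,2]$. Since $\alpha_i=-d^c\vartheta$, Stokes' theorem for $\chi_1(\vartheta)\alpha_i$ gives
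\[
\int_u\chi_1'(\vartheta)\,d\vartheta\wedge d^c\vartheta=\int_u\chi_1(\vartheta)\,d\alpha_i\le C\epsilon\;.
\]
On $P$ we use here $\alpha_i^P+\chi(\Upsilon^*\alpha_i-\alpha_i^P)$ in place of $\alpha_i$. Its differential is $\pi^*\Omega_i+O(\tau)$.

Now view $\sigma_i\circ u$ as a holomorphic curve in the complement of the zero section of $L_i$. The Hermitian form $\omega_X+d\vartheta\wedge d^c\vartheta$ on this manifold is invariant under scaling, and depends neither on $\epsilon$ nor on $\tau$. The part of the curve in $\{1\le\vartheta\le2\}$ has area at most $C\epsilon$. For small $\epsilon$, the monotonicity lemma shows that the curve does not reach $\{\vartheta=3/2\}$.

(iii) For $E=E_0,E_\infty,E_j$ let $\ell_E=\ell_i^P,-\ell_i^P,\ell_j^P$, and let $\alpha_E=d^c\ell_E$ with respect to $J^P$. By Lemma~\ref{lem:ruled}.(ii), computing $d^c\ell_E$ with $J'$ instead changes it by a bounded form. So on $J'$--complex lines near $E$, the form $d\ell_E\wedge\alpha_E$ is bounded below by a multiple of $\omega'$.

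Let $\chi_2(\ell_E)$ be a cut-off function that is supported near $E$, equals $1$ closer to $E$, and increases very slowly. Then $d(\chi_2(\ell_E)\alpha_E)\ge-C\omega'$ on complex lines. Apply Stokes' theorem on both sides of a loop $\gamma=u(s,\cdot)$ on which $\chi_2=1$. We get
\[
\Bigl|\int_\gamma\alpha_E\Bigr|\le u\cdot E+C\epsilon\le2\;.
\]
Near any point, $\lambda'$ is the sum of a smooth form and a combination of the $\alpha_E$ for the divisors through that point. The absolute values of the coefficients add up to at most $w$. So loops that converge to a point outside $V$ have action at most $2w+o(1)$. But by the energy identity their action is at least $\A(x_+)-w_i-\eta>3w-\eta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invert}]
By \eqref{eq:energyP}, all solutions counted below are small. By Lemma~\ref{lem:small}.(ii), we may compute the differential and $\Theta$ on the windows in $P$.

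Consider a limit of a sequence of small solutions in $P$, translated by arbitrary amounts. It does not lie in a divisor, since it would then be a holomorphic cylinder of finite energy with constant limits, contrary to Lemma~\ref{lem:small}.(iii). For the same reason the sequence breaks only at non-degenerate orbits. By positivity of intersections and Lemma~\ref{lem:small}.(i), all components of the limit contribute non-negatively to the local intersection numbers with the divisors, and a bubble uses up an intersection with both $E_0$ and $E_\infty$. So bubbling can only occur when there are two prescribed points and they collide.

Define $\Psi$ by counting rigid solutions that meet $E_\infty$ at $z_0$ and avoid $E_0$. By what we have just seen it is a chain map on the windows, and by \eqref{eq:energyP} it lowers the action by at least $w_i-\epsilon$.

Next consider the solutions that meet $E_0$ at $z_0$ and $E_\infty$ at $(\varrho,0)$, with $\varrho\in(0,\infty)$ a parameter. For $\varrho\to\infty$ they break into the pairs counted by $\Psi\Theta$. For $\varrho\to0$, where we switch off $\mathfrak h$, a sphere has to bubble off, because $E_0\cap E_\infty=\emptyset$. It has $m=1$, and what remains is a possibly broken Floer trajectory that avoids the divisors. The sphere contributes $4$ to the index, and the two incidence conditions subtract $4$. So this happens only in families of dimension at least $1$. In dimension $1$ the trajectory is the constant one at $x=x_-=x_+$.

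By the gluing theorem for a sphere bubble, as in the proof of the associativity of quantum multiplication \cite{MS}, these ends correspond to the spheres with $m=1$ through $x(0)$. Such spheres are simple and cannot break. They are regular after a small perturbation of $J'$ in $\{\norm e>20\tau\}$ away from the divisors. Their number modulo $2$ does not change as we deform $(\omega',J')$ to $(\omega^P,J^P)$. For $J^P$ the only one is the fiber through $x(0)$, which is regular.

Hence $\Psi\Theta$ is chain homotopic to $\iota$. Taking $\varrho<0$ gives the same for $\Theta\Psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Put $\Xi=\Theta+\Theta'\colon C^{>a}\to C^{>a+w_i}$. Filter the mapping cone of $\Xi$ by giving a generator $x$ of the target the level $\A(x)$, and a generator $x$ of the source the level $\A(x)+w_i$.

For $v\ge a+3\epsilon$ let $Q_v$ be the homology of the cone in the window $(v+w_i-3\epsilon,v+w_i]$. Since $1/2\le w_i-3\epsilon$, the map $\Theta'$ does not contribute in such a window. So there are exact sequences
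\[
\HF_v\xrightarrow{\ \Theta\ }\HF_{v+w_i}\longrightarrow Q_v\longrightarrow\HF_v\xrightarrow{\ \Theta\ }\HF_{v+w_i}\;,
\]
compatible with $\iota$. By Proposition~\ref{prop:invert}, the map $\iota$ kills both the kernel and the cokernel of $\Theta$. Hence $\iota^2\colon Q_v\to Q_{v+2\epsilon}$ is zero. This means that every cycle of the cone of level at most $v+w_i$ is homologous to one of level at most $v+w_i-\epsilon$. By induction, every cycle is homologous to one of level at most $a+w_i+3\epsilon$.

Apply this to a cycle $x\in C^{>a+w_i}$. We find chains $y\in C^{>a}$ and $x'$ such that $\partial y$ has action at most $a+3\epsilon$, and $x+\Xi y+\partial x'$ has action at most $a+w_i+3\epsilon$. By Proposition~\ref{prop:slow}, we have $\Xi y=\partial\Lambda y$ up to terms of action at most $a+Nw_i+3\epsilon$. So $x$ becomes a boundary in $C^{>a+Nw_i+1}$.

Thus the map $\HF^{>a+w_i}(H)\to\HF^{>a+Nw_i+1}(H)$ is zero. By (S4), we conclude that $c(H)\le a+Nw_i+1\le6Nw$.
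\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:weinstein}.

\section{Examples and applications}

Theorem~\ref{thm:weinstein} has no hypothesis to check, so every smooth affine variety is an example. We first note that its conclusion cannot be strengthened to contractible orbits.

\begin{example}
The link at infinity of $(\C^*)^n$ is the unit cotangent bundle of the $n$--torus. The Reeb flow of a flat metric has no contractible closed orbit, which is why the criteria of \cite{NR} do not apply to it. The orbits in Theorems~\ref{thm:main} and~\ref{thm:weinstein} may therefore be non-contractible, even in $U$.
\end{example}

\begin{example}
Let $X_0$ be any projective manifold, and let $D_0\subset X_0$ be the support of an effective ample divisor. Then $X_0\setminus D_0$ is smooth and affine, and its link at infinity is the boundary of a regular neighborhood of $D_0$. So this contact manifold satisfies the Weinstein conjecture. The manifold $X_0$ may be abelian, Calabi--Yau or of general type, so that no rational curve passes through its very general point. The divisor may have arbitrary singularities and may contain any number of rational curves.
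\end{example}

\begin{example}
Let $U$ be a contractible smooth affine variety of dimension $n\ge3$. Then $U$ is the interior of a handlebody with handles of index at most $n$, so its link at infinity is simply connected. By the $h$--cobordism theorem the link is diffeomorphic to the sphere of dimension $2n-1$. All contact structures on spheres that arise in this way satisfy the Weinstein conjecture.
\end{example}

Theorem~\ref{thm:main} also applies to hypersurfaces that need not be contactomorphic to the link.

\begin{lemma}
Let $M$ be a closed hypersurface of contact type in a smooth affine variety $U$. If $M$ bounds a compact domain that contains the skeleton in its interior, then $M$ carries a closed characteristic.
\end{lemma}

\begin{proof}
A collar of $M$ is foliated by hypersurfaces whose characteristic foliations are conjugate to that of $M$. If $M$ had no closed characteristic, functions of the collar coordinate would give slow step functions of every height.
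\end{proof}

We have used algebraicity twice: the poles need a divisor at infinity, and their inverses need its components to be smooth and to cross normally. A general Stein domain has no such compactification, and our argument says nothing about its boundary.

\end{document}
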